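\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,esint}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cA}{\mathscr{A}}
\newcommand{\cC}{\mathscr{C}}
\newcommand{\cD}{\mathscr{D}}
\newcommand{\cE}{\mathscr{E}}
\newcommand{\cP}{\mathscr{P}}
\newcommand{\cS}{\mathscr{S}}
\newcommand{\cT}{\mathscr{T}}
\newcommand{\cW}{\mathscr{W}}
\newcommand{\ve}{\varepsilon}
\newcommand{\lec}{\lesssim}
\newcommand{\gec}{\gtrsim}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\lip}{lip}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\Tree}{Tree}
\DeclareMathOperator{\err}{err}

\theoremstyle{plain}
\newtheorem*{maintheorem}{Main Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
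\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\begin{document}

\title[Sobolev inequalities and uniform rectifiability]{Sobolev Inequalities, Partial Poincar\'e Inequalities and Uniform Rectifiability}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We characterize the uniformly rectifiable subsets of $\R^n$, or of any superreflexive Banach space, by a Poincar\'e inequality that is required only on a fixed fraction of each ball and that allows a Carleson set of jumps. In particular, an Ahlfors regular set supporting a Sobolev or isoperimetric inequality has integer dimension and is uniformly rectifiable, whether or not it is connected. The characterization fails in every space that is not superreflexive.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Let $Y$ be a real Banach space, for instance $\R^n$, and let $s>0$. A closed set $X\subseteq Y$ with more than one point is {\it Ahlfors $s$-regular} if it is the support of a measure $\mu$ such that, for some $A\geq 1$ and every ball $B$,
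\[
A^{-1}r_B^s\leq \mu(B)\leq Ar_B^s .
\]
Here and below, ``every ball'' refers to closed balls centered on $X$ with radius $0<r_B<\diam X$. The set supports a {\it weak $(1,p)$-Poincar\'e inequality} \cite{HK98} if there are $C,\lambda\geq 1$ with
\begin{equation}\label{e:PI}
\fint_B|u-u_B|\,d\mu\leq Cr_B\Big(\fint_{\lambda B}g^p\,d\mu\Big)^{1/p}
\end{equation}
for every ball, every Lipschitz $u:X\to\R$, and every upper gradient $g$ of $u$. An upper gradient is a Borel function whose integral along any rectifiable curve in $X$ bounds the change of $u$ between the endpoints. For $p<\infty$, restricting to Lipschitz functions makes no difference \cite[Theorem 2]{Kei03}.

The differentiation theorems of Cheeger \cite{Che99} and of Cheeger and Kleiner \cite{CK09} show that \eqref{e:PI} strongly constrains the infinitesimal geometry of $X$. Azzam found a quantitative counterpart. Following David and Semmes \cite{DS91,DS93}, we call $X$ {\it uniformly rectifiable} (UR) if $s=d$ is an integer and there are $c,L>0$ such that every ball $B$ contains a compact set $E\subseteq X$, with $\mu(E)\geq c\mu(B)$, that is $L$-bi-Lipschitz equivalent to a subset of $\R^d$.

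\begin{theorem}[Azzam \cite{Azz21}]\label{t:azzam}
If $n>d\geq2$ are integers, then an Ahlfors $d$-regular subset of $\R^n$ with a weak $(1,d)$-Poincar\'e inequality is UR.
\end{theorem}

A Poincar\'e inequality makes $X$ quasiconvex, whereas a UR set can be totally disconnected. So the hypothesis is far from necessary. We weaken it in two ways and arrive at a condition that is both necessary and sufficient.

First, we ask for control of $u$ only on a fraction of the ball, and this fraction may depend on $u$. Write $\osc(u,E)$ for the oscillation of $u$ on $E\cap X$, and for $0<\kappa<1$ put
\[
\osc_\kappa(u,B)=\inf\{\osc(u,E): E\subseteq B,\ \mu(E)\geq\kappa\mu(B)\}.
\]
Second, we let the gradient see jumps at some positive scales. Put
\[
Du(x,t)=\frac{\osc(u,B(x,t))}{t}\quad(t>0),\qquad Du(x,0)=\lip u(x):=\lim_{r\to0}\Lip(u|_{B(x,r)\cap X}).
\]
Let $\hat B=(B\cap X)\times[0,r_B]$. A Borel measure $\nu$ on $X\times[0,\infty)$ is a {\it Carleson measure} with constant $\Lambda$ if $\nu(\hat B)\leq\Lambda\mu(B)$ for every ball. The basic example is $\mu$ itself, placed on $X\times\{0\}$.

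\begin{maintheorem}
Let $X$ be an Ahlfors $s$-regular subset of $\R^n$, or of any superreflexive Banach space $Y$, where $s>0$ is real. Let $1\leq p<\infty$. The following are equivalent.
\begin{enumerate}
\item The number $s$ is an integer and $X$ is UR.
\item There are $\kappa\in(0,1)$ and a Carleson measure $\nu$ such that, for every ball $B$ and every Lipschitz $u:X\to\R$,
\begin{equation}\label{e:partial}
\osc_\kappa(u,B)\leq r_B\Big(\frac1{\mu(B)}\int_{\hat B}(Du)^p\,d\nu\Big)^{1/p}.
\end{equation}
\end{enumerate}
The constants in each condition depend only on those in the other and on $p,s,A$ and $Y$.
\end{maintheorem}

We call \eqref{e:partial} a {\it partial Poincar\'e inequality}. With $\nu$ a multiple of $\mu$, it follows from \eqref{e:PI}, so Theorem \ref{t:azzam} is a special case. It also follows from a Sobolev inequality, and this is our main application.

\begin{corollary}\label{c:sobolev}
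Let $X$ be as in the Main Theorem and $1\leq p<q<\infty$. Suppose that $X$ satisfies \eqref{e:PI}, or that
\begin{equation}\label{e:sobolev}
\Big(\fint_B|u|^q\,d\mu\Big)^{1/q}\leq C\Big(\fint_{2B}\big((r_B\lip u)^p+|u|^p\big)\,d\mu\Big)^{1/p}
\end{equation}
for every ball and every Lipschitz $u$. Then $s$ is an integer and $X$ is UR.
\end{corollary}

The Poincar\'e inequality implies \eqref{e:sobolev} for some $q>p$ \cite{HaK00}. The converse is false, as two parallel planes show. In Euclidean space we obtain the following statement. For $p=1$ its hypothesis is the functional form of the isoperimetric inequality.

\begin{corollary}\label{c:measure}
Let $1\leq p<s$, and let $\mu\neq 0$ be a Radon measure on $\R^n$ with $\mu(B(x,r))\leq Ar^s$ for all $x$ and $r$. If
\[
\|u\|_{L^{sp/(s-p)}(\mu)}\leq C\|\nabla u\|_{L^p(\mu)}\quad\text{for all }u\in C_c^\infty(\R^n),
\]
then $s$ is an integer, $\mu$ is Ahlfors $s$-regular, and its support is UR.
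\end{corollary}

The class of ambient spaces in the Main Theorem cannot be enlarged, even under a full Poincar\'e inequality.

\begin{theorem}\label{t:sharp}
Let $2<p<\infty$. Every Banach space that is not superreflexive contains a compact Ahlfors $2$-regular set that supports a weak $(1,p)$-Poincar\'e inequality and is not UR.
\end{theorem}

Thus the Main Theorem holds in $Y$ if and only if $Y$ is superreflexive. We do not treat $p\leq 2$ in Theorem \ref{t:sharp}. In Section \ref{s:sharp} we also show that $p=\infty$ cannot be allowed in \eqref{e:PI}, already in $\R^4$. We show too that Ahlfors regularity cannot be relaxed to doubling in the Main Theorem, already in Hilbert space.

Besides \cite{Azz21}, the closest earlier results are the following. Hyde, Villa and Violo \cite{HVV26} proved that a bounded UR subset of $\R^n$ lies in an Ahlfors regular subset of $\R^{n+1}$ with a $(1,1)$-Poincar\'e inequality. They connect the set by bridges, and $\nu$ can be viewed as an intrinsic substitute for these. Merlo \cite{Mer26} proved the WALA conjecture: a regular set in $\R^n$ is UR if all Lipschitz functions on it are nearly affine at most scales and locations. His proof is organized around cubes with invariant directions. Our notion of invariance is akin to his, although we produce the directions differently and use none of his results. For varifolds, Menne \cite{Men16} proved Sobolev--Poincar\'e inequalities with several medians, which are close in spirit to \eqref{e:partial}.

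Here is an outline of the proof. As in \cite{Azz21}, we look for one direction at a time, transversal to a given subspace $V$ of dimension less than $s$. We find a linear functional that vanishes on $V$ and is not nearly constant on any $\kappa$-fraction of a given ball. By \eqref{e:partial}, it cannot be approximated by functions with small gradient. Duality turns this into a discrete flow on $X$ with flux across $V$. (Discrete flows were used to study Poincar\'e inequalities in \cite{FO19,DEKS21}.) The averages of the flow form a martingale. Where this martingale is nearly constant, $\mu$ is nearly invariant under translation in its direction. This is a quantitative form of a familiar property of blow-ups of normal currents. Repeating the step shows that $s$ is an integer and that $X$ looks like a union of parallel $s$-planes at most scales. We then count sheets by projecting, in the manner of \cite{Dav88,Jon88}, and glue the projections as in \cite[Section 16]{DS91}. No constant in the Main Theorem comes from a compactness argument.

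\section{Preliminaries}

\subsection{Notation}

We write $a\lec b$ for $a\leq Cb$, and $a\sim b$ for $a\lec b\lec a$. Implied constants may depend on $s,A,Y,p$ and on the constants in the condition being assumed. Other dependence is shown by subscripts. All norms are denoted by $|\cdot|$. The set $X$ is complete and doubling, so its closed bounded subsets are compact.

\subsection{Superreflexive spaces}

We use two facts about a superreflexive space $Y$; see \cite{Pis16} for both. By Pisier's theorem \cite{Pis75}, there are $q_Y\in[2,\infty)$ and $C_Y$ such that every $Y$-valued martingale $(G_k)$ satisfies
\begin{equation}\label{e:pisier}
\sum_k\mathbb E|G_{k+1}-G_k|^{q_Y}\leq C_Y\sup_k\mathbb E|G_k|^{q_Y}.
\end{equation}
By Enflo's theorem \cite{Enf72}, $Y$ has an equivalent uniformly smooth norm. Hence there is a function $\psi:Y\to[0,1]$, equal to $1$ near the origin and supported in the unit ball, whose derivative $\psi'$ is bounded and uniformly continuous. In $\R^n$ both facts are elementary, with $q_Y=2$.

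\subsection{Christ--David cubes}

By \cite{Dav88,Chr90} and \cite[Theorem 2.2]{HK12}, there are absolute constants $\rho,c_0\in(0,1/10)$ with the following property. Put $\ell_j=2\rho^j$. For each $j$ with $\ell_j<\diam X$ there is a Borel partition $\cD_j$ of $X$, the partition $\cD_{j+1}$ refines $\cD_j$, and each $Q\in\cD_j$ has a center $\zeta_Q$ with
\[
X\cap c_0B_Q\subseteq Q\subseteq B_Q:=B(\zeta_Q,\ell(Q)),\qquad \ell(Q):=\ell_j .
\]
Cubes of different generations are regarded as different, and $P\subseteq Q$ means that $P$ is $Q$ or a descendant of $Q$. The {\it mass} of a family of cubes is $\|\cA\|=\sum_{Q\in\cA}\mu(Q)$.

\begin{lemma}\label{l:boundary}
For a cube $S$ and $K\geq1$, let $\partial_KS=\{Q\subseteq S: X\cap KB_Q\not\subseteq S\}$. Then $\|\partial_KS\|\lec_K\mu(S)$. Moreover, for $0<\tau<1/2$,
\[
\mu(\{x\in S:\dist(x,X\setminus S)<\tau\ell(S)\})\lec\frac{\mu(S)}{\log(1/\tau)}.
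\]
\end{lemma}

\begin{proof}
If $Q\in\partial_KS$ and $x\in X\cap\frac{c_0}2B_Q$, then $\dist(x,X\setminus S)\sim_K\ell(Q)$. So these smaller balls have bounded overlap, which gives the first claim. A point of the set in the second claim lies in $\gec\log(1/\tau)$ cubes of $\partial_2S$.
\end{proof}

The next lemma is the familiar linear bound for well-separated pairs \cite{CaK95}.

\begin{lemma}\label{l:count}
Let $F\subseteq X$ be finite, $K\geq1$ and $\ve\in(0,1)$. The number of cubes $Q$ such that $KB_Q$ contains two points of $F$ at distance at least $\ve\ell(Q)$ is $\lec_{K,\ve}\#F$.
\end{lemma}

\begin{proof}
Choose increasing maximal $\ell_j$-separated subsets $F_j\subseteq F$, $j\in\Z$. Fix $n$ with $\rho^n\leq\ve/3$ and $\rho^{-n}>2K+2$. If $Q\in\cD_j$ is as in the statement, then $(K+1)B_Q$ contains two distinct points of $F_{j+n}$. They are closer than $\ell_{j-n}$, so one of them lies in $F_{j+n}\setminus F_{j-n}$. A given point of $F$ plays this role in at most $2n$ generations, and for boundedly many cubes in each.
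\end{proof}

\subsection{Stopping families}

We work above a finest generation $J$, on which no constant will depend. Let $\cD(R)$ be the set of cubes $Q\subseteq R$ of generation at most $J$. A {\it stopping family} for $R_0$ is a family $\cS\subseteq\cD(R_0)$ containing $R_0$ and all its descendants of generation $J$.

The {\it leaves} of $S\in\cS$ are the maximal cubes of $\cS$ strictly below $S$. They partition $S$ unless $S\in\cD_J$. We let $\Tree(S)$ consist of the cubes of $\cD(S)\setminus\{S\}$ that are contained in no leaf. The trees, some of which may be empty, partition $\cD(R_0)\setminus\cS$. If $\cS$ is enlarged, each new tree lies in an old one.

A cube $Q\in\Tree(S)\cap\cD_j$ is {\it $(K,m)$-deep} if every cube of $\cD_{j+m}$ that meets $KB_Q$ belongs to $\Tree(S)$.

\begin{lemma}\label{l:deep}
The cubes of $\cD(R_0)$ that are not $(K,m)$-deep have mass $\lec_{K,m}\|\cS\|$.
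\end{lemma}

\begin{proof}
The cubes in $\cS$, in the last $m+1$ generations, or in some $\partial_KS$ with $S\in\cS$ have acceptable mass, by Lemma \ref{l:boundary}. Let $Q\in\Tree(S)$ be any other cube that is not deep. Then $KB_Q$ meets a leaf $S'$ of $S$ with $\ell(S')\geq\rho^m\ell(Q)$.

For a given $S'$, the cubes $Q$ with $\ell(Q)\geq\ell(S')$ have mass $\lec_{K,m}\mu(S')$. If $\ell(Q)<\ell(S')$, let $Q'$ be the ancestor of $Q$ in the generation of $S'$. Then $Q'\neq S'$, so $Q\in\partial_KQ'$. There are $\lec_K1$ choices of $Q'$ for each $S'$, and Lemma \ref{l:boundary} applies again.
\end{proof}

\section{Proof of the Main Theorem}\label{s:main}

Let $0<\eta<1$. We say that a subspace $V\subseteq Y$ is {\it $\eta$-invariant at $Q$} if
\[
\dist(x+w,X)\leq\eta\ell(Q)\quad\text{for all }x\in X\cap\eta^{-1}B_Q\text{ and }w\in V\text{ with }|w|\leq\eta^{-1}\ell(Q).
\]
We deduce the Main Theorem from three lemmas, which are proved in the next three sections.

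\begin{lemma}[Transversal Direction Lemma]\label{l:direction}
Assume condition (2) of the Main Theorem. There is $\theta\in(0,1)$, with $\theta\gec 1$, such that the following holds for all $\eta\in(0,1)$, all $R_0$ and $J$, and every subspace $V$ with $\dim V<s$. There is a stopping family $\cS$ for $R_0$ with $\|\cS\|\lec_\eta\mu(R_0)$, and for each nonempty tree there is a unit vector $v$ with $\dist(v,V)\geq\theta$ such that $\R v$ is $\eta$-invariant at every cube of that tree.
\end{lemma}

\begin{lemma}[Single Sheet Lemma]\label{l:sheet}
Let $s=d$ be an integer. For each $\ve\in(0,1)$ there is $\eta>0$ with the following property. Let $\cS$ be a stopping family such that each nonempty $\Tree(S)$ has a $d$-dimensional subspace $V_S$ that is $\eta$-invariant at all of its cubes. Then
\begin{equation}\label{e:flat}
\dist(y-\zeta_Q,V_S)\leq\ve\ell(Q)\quad\text{for all }y\in X\cap3B_Q
\end{equation}
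holds for all $S\in\cS$ and $Q\in\Tree(S)$, apart from a family of cubes $Q$ of mass $\lec_\ve\|\cS\|$.
\end{lemma}

\begin{lemma}\label{l:converse}
If $X$ is UR, then condition (2) of the Main Theorem holds.
\end{lemma}

Given these, it remains to show that (2) implies (1). Assume (2) and fix a cube $R_0$.

\medskip\noindent{\bf Step 1: invariant planes.} We claim that for each integer $0\leq k\leq\lceil s\rceil$ and each $\eta$, there is a stopping family of mass $\lec_\eta\mu(R_0)$ such that each nonempty tree has a $k$-dimensional subspace that is $\eta$-invariant at all of its cubes.

For $k=0$ this is trivial. Suppose that $k<s$ and that $\cS$ works for $k$ and $\eta'=\theta\eta/4$, with subspaces $V_S$. For each $S$ with nonempty tree, apply Lemma \ref{l:direction} to $S$, $V_S$ and $\eta'$, obtaining a family $\cS^S$. Add the cubes of $\cS^S\cap\Tree(S)$ to $\cS$. The mass is still $\lec_\eta\mu(R_0)$. Each new tree lies in some $\Tree(S)$ and in a tree of $\cS^S$, which has a vector $v$.

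Any $w\in V_S+\R v$ can be written as $w'+tv$ with $w'\in V_S$ and $|w'|,|t|\leq2|w|/\theta$. Use the $\eta'$-invariance of $V_S$ and then that of $\R v$. This shows that $V_S+\R v$ is $\eta$-invariant on the new tree, and proves the claim.

\medskip\noindent{\bf Step 2: the dimension is an integer.} Take $k=\lceil s\rceil$. The mass of $\cD(R_0)$ tends to infinity with $J$. So for every $\eta$, some $k$-dimensional subspace is $\eta$-invariant at some cube $Q$. Its unit ball contains at least $(3\eta)^{-k}$ points that are $3\eta$-separated. Hence $X\cap2B_Q$ contains as many points that are $\eta\ell(Q)$-separated. Regularity gives $\eta^{-k}\lec\eta^{-s}$ for all $\eta$, so $s=k=:d$.

\medskip\noindent{\bf Step 3: a bi-Lipschitz map for each tree.} Let $\ve=c_0\rho/(4d+4)$. Apply Step 1 and Lemma \ref{l:sheet}, and add the exceptional cubes to the family. We get a stopping family $\cS$, with $\|\cS\|\lec\mu(R_0)$, such that \eqref{e:flat} holds throughout each tree with one fixed subspace. Let $\cS^+$ consist of the cubes of $\cS$ and their children in $\cD(R_0)$.

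We claim that there is $L_0\sim1$ such that, for each $S\in\cS^+\setminus\cD_J$, the centers of the $\cS^+$-leaves of $S$ admit an $L_0$-bi-Lipschitz map $h_S$ into $\R^d$. After a translation we will then have $|h_S|\leq2L_0\ell(S)$.

If $S\in\cS$, its leaves are its children. Their centers are boundedly many points at mutual distances $\sim\ell(S)$, so the claim is clear. Otherwise $S$ and its $\cS^+$-tree lie in a single tree of $\cS$, with subspace $V$. Let $\pi:Y\to V$ be a linear projection of norm at most $d$. For distinct leaves $P,P'$ we have
\begin{equation}\label{e:centers}
\Delta:=|\zeta_P-\zeta_{P'}|\geq c_0\max\{\ell(P),\ell(P')\}.
\end{equation}
Let $Q\subseteq S$ be the smallest cube strictly above $P$ with $\zeta_{P'}\in3B_Q$. By minimality and \eqref{e:centers}, $\ell(Q)\leq\Delta/(c_0\rho)$. So \eqref{e:flat} gives
\[
|\pi(\zeta_P-\zeta_{P'})|\geq\Delta-(d+1)\dist(\zeta_P-\zeta_{P'},V)\geq\Delta-2(d+1)\ve\ell(Q)\geq\Delta/2 .
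\]
Since $V$ is $d$-isomorphic to $\R^d$, the claim follows.

\medskip\noindent{\bf Step 4: gluing.} For $x\in R_0$, let $R_0=S_0(x),S_1(x),\dots,S_{n(x)}(x)\in\cD_J$ be the cubes of $\cS^+$ containing $x$, in decreasing order. With $\gamma=c_0/(16L_0^2)$, define
\[
H(x)=\sum_{i<n(x)}\gamma^i\,h_{S_i(x)}(\zeta_{S_{i+1}(x)}).
\]
Let $G$ be the set of $x\in R_0$ such that $n(x)\leq n_0$ and $\dist(x,X\setminus S_i(x))\geq\tau\ell(S_i(x))$ for all $i$. Since $\|\cS^+\|\lec\mu(R_0)$, Chebyshev's inequality and Lemma \ref{l:boundary} give $n_0,\tau\sim1$ with $\mu(G)\geq\mu(R_0)/2$.

Let $x,y\in G$ lie in different cubes of $\cD_J$. Let $i$ be the last index with $S_i(x)=S_i(y)$, and put $P=S_{i+1}(x)$ and $P'=S_{i+1}(y)$. Both $\ell(P)$ and $\ell(P')$ are at most $\min\{\Delta/c_0,|x-y|/\tau\}$, so $\Delta\sim|x-y|$. In $H(x)-H(y)$, the terms of index less than $i$ cancel. The term of index $i$ has size between $\gamma^i\Delta/L_0$ and $\gamma^iL_0\Delta$. The later terms total at most $8L_0\gamma^{i+1}\Delta/c_0=\gamma^i\Delta/(2L_0)$. Since $i<n_0$, and since $H$ is constant on each cube of $\cD_J$, there is $L\sim1$ with
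\[
L^{-1}|x-y|-2\ell_J\leq|H(x)-H(y)|\leq L|x-y|\quad\text{for all }x,y\in G.
\]

Extend $H|_G$ to a Lipschitz map on $\overline{R_0}$ and let $J\to\infty$. Along a subsequence, the sets $\overline G$ converge in the Hausdorff metric to a compact set $E\subseteq\overline{R_0}$, and the maps converge uniformly. Then $\mu(E)\geq\mu(R_0)/2$, and the limit map is $L$-bi-Lipschitz on $E$. Every ball contains a cube of comparable size, so $X$ is UR. \qed

\section{Proof of the Transversal Direction Lemma}

Fix $R_0$, $J$ and $V$. We have $Du\leq2\Lip(u)$. So for any $\delta>0$, \eqref{e:partial} and Young's inequality give
\begin{equation}\label{e:working}
\osc_\kappa(u,B)\leq\frac{r_B}{\mu(B)}\int_{\hat B}Du\,d\nu+\delta r_B\Lip(u),
\end{equation}
after $\nu$ is multiplied by a constant depending on $\delta$ and $p$. We will fix $\delta$ in terms of $\kappa,s,A$ only, and use nothing but \eqref{e:working}.

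Put $w(Q)=\nu(Q\times(\rho\ell(Q),\ell(Q)])$ for cubes of generation less than $J$, and $w(Q)=\nu(Q\times[0,\ell_J])$ for $Q\in\cD_J$. The Carleson condition gives
\begin{equation}\label{e:w}
\sum_{P\in\cD(Q)}w(P)\lec\mu(Q).
\end{equation}

\subsection{A functional that does not concentrate}

\begin{lemma}\label{l:functional}
There is $h>0$, depending only on $\kappa,s,A$, such that for every ball $B$ there is $f\in Y^*$ with $|f|\leq1$, $f|_V=0$ and $\osc_\kappa(f,B)\geq hr_B$.
\end{lemma}

\begin{proof}
Let $r=r_B$, let $k=\dim V\leq\lceil s\rceil-1$, and let $x,y$ be independent points with law $\mu|_B/\mu(B)$. For $0<t<1$, the ball of radius $3r$ in $V$ is covered by $(7/t)^k$ balls of radius $tr$. So the probability that $\dist(x-y,V)\leq tr$ is at most $C(s,A)t^{s-k}$. Fix $t=t(\kappa,s,A)$ so that this is at most $\kappa^2/4$.

Let $x_1,\dots,x_n$ be a maximal $tr/8$-separated subset of $X\cap B$. Then $n\leq n_1(\kappa,s,A)$. Choose $f_{ij}\in Y^*$ of norm at most $1$, vanishing on $V$, with $f_{ij}(x_i-x_j)=\dist(x_i-x_j,V)$. Let $f=n^{-2}\sum\xi_{ij}f_{ij}$, where the $\xi_{ij}$ are independent and uniform on $[-1,1]$.

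If $\dist(x-y,V)>tr$, then $f_{ij}(x-y)\geq tr/2$ for some $i,j$. Conditioning on the other coefficients, we see that $|f(x-y)|\leq hr$ with probability at most $2hn^2/t$. Take $h=\kappa^2t/(8n_1^2)$. By Fubini's theorem, for some choice of $f$ the probability over $x,y$ that $|f(x-y)|\leq hr$ is at most $\kappa^2/2$. Hence $\osc(f,E)>hr$ whenever $E\subseteq B$ and $\mu(E)\geq\kappa\mu(B)$.
\end{proof}

\subsection{Constructing a flow}

Fix $m_0\geq1$ with $4\rho^{m_0}\leq hc_0/8$, and let $R$ be a cube of generation at most $J-m_0$. Let $N$ be the set of centers of the cubes in $\cD(R)\cap\cD_J$. An {\it edge at} $Q\in\cD(R)$ is a triple $e=(Q,a,b)$ with $a,b\in N\cap4B_Q$. For $g:N\to\R$ put
\[
dg(e)=\frac{g(b)-g(a)}{\ell(Q)},\qquad\vec e=\frac{b-a}{\ell(Q)} .
\]
Given real numbers $\omega(e)$, let
\[
\alpha(Q)=\sum_{e\text{ at }Q}|\omega(e)|,\qquad T(Q)=\sum_{e\text{ at }Q}\omega(e)\vec e\in Y .
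\]
Since $|\vec e\,|\leq8$, we have $|T(Q)|\leq8\alpha(Q)$.

\begin{lemma}\label{l:flow}
There are $f\in Y^*$ with $|f|\leq1$ and $f|_V=0$, and real numbers $\omega(e)$ and $\sigma(a)$, $a\in N$, such that
\begin{gather}
\sum_e\omega(e)\,dg(e)=\sum_a\sigma(a)g(a)\ \text{ for all }g,\qquad\sum_a|\sigma(a)|\lec\frac{\mu(R)}{\ell(R)},\label{e:div}\\
\sum_{Q\in\cD(R)}f(T(Q))\geq\frac h2\mu(R),\label{e:flux}\\
\sum_{Q\in\cA}\alpha(Q)\leq C_1\sum_{Q\in\cA}w(Q)+\frac h{64}\mu(R)\quad\text{for all }\cA\subseteq\cD(R).\label{e:capacity}
\end{gather}
Here $C_1$ depends only on $s$ and $A$.
\end{lemma}

\begin{proof}
In this proof, implied constants depend only on $s$ and $A$. Let $r=c_0\ell(R)/4$ and $B=B(\zeta_R,r)$. Then $X\cap4B\subseteq R$ and $4\ell_J\leq hr/2$. Take $f$ from Lemma \ref{l:functional}.

Given $g:N\to\R$, define on $R$
\[
u=\frac{\sum_ag(a)\phi_a}{\sum_a\phi_a},\qquad\phi_a(x)=(2\ell_J-|x-a|)_+ .
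\]
The denominator is at least $\ell_J$, and the supports of the $\phi_a$ have bounded overlap. So $u(x)$ is an average of values of $g$ on $B(x,2\ell_J)$. Moreover, $u$ is Lipschitz on $R\cap B(x,\ell_J)$ with constant $\lec\osc(g,N\cap B(x,3\ell_J))/\ell_J$. In particular $\Lip(u)\lec\Lip(g)$. Extend $u$ to $X$ with the same Lipschitz constant.

Let $g_Q=\max_{e\text{ at }Q}|dg(e)|$. For distinct $a,b\in N$, the smallest $Q\in\cD(R)$ with $a\in Q$ and $b\in4B_Q$ has $\ell(Q)\lec|a-b|$. Hence $\Lip(u)\lec\max_Qg_Q$. If $(x,t)\in\hat B$, and $Q\in\cD(R)$ is the smallest cube containing $x$ with $\ell(Q)\geq t$, then the properties of $u$ give $Du(x,t)\lec g_Q$. Thus $\int_{\hat B}Du\,d\nu\lec\sum_Qw(Q)g_Q$. Finally, $|u-f|\leq\max_N|g-f|+2\ell_J$ on $R$, so
\[
hr\leq\osc_\kappa(f,B)\leq\osc_\kappa(u,B)+2\max_N|g-f|+hr/2 .
\]
Combining these estimates with \eqref{e:working}, we find $C_1=C_1(s,A)$ such that
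\begin{equation}\label{e:distance}
\|(g-f,dg)\|_*\geq\frac h2\mu(R)\quad\text{for all }g .
\end{equation}
Here, for functions $\phi$ on $N$ and $\xi$ on the edges,
\[
\|(\phi,\xi)\|_*=\frac{2\mu(R)}r\max|\phi|+C_1\sum_Qw(Q)\max_{e\text{ at }Q}|\xi(e)|+C_1\delta\mu(R)\max|\xi| .
\]
We now fix $\delta=h/(64C_1)$.

By \eqref{e:distance} and the Hahn--Banach theorem, there is a linear functional
\[
(\phi,\xi)\mapsto\sum_a\sigma(a)\phi(a)-\sum_e\omega(e)\xi(e)
\]
that is dominated by $\|\cdot\|_*$, vanishes on all pairs $(g,dg)$, and is at least $\frac h2\mu(R)$ at $(f,0)$. This gives \eqref{e:div}. Since $df(e)=f(\vec e\,)$, it also gives \eqref{e:flux}. For \eqref{e:capacity}, take $\phi=0$, and let $\xi$ be the sign of $\omega$ on the edges at cubes of $\cA$ and zero elsewhere.
\end{proof}

\subsection{Keeping the flow transversal}

For $Q\in\cD(R)$ put
\[
\hat\alpha(Q)=\sum_{P\in\cD(Q)}\alpha(P),\qquad F_Q=\frac1{\mu(Q)}\sum_{P\in\cD(Q)}T(P).
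\]
By \eqref{e:w} and \eqref{e:capacity}, $\hat\alpha(R)\leq C_2\mu(R)$ with $C_2\lec1$. Let $M\geq C_2$. We {\it stop} at the maximal cubes $Q\in\cD(R)$ for which $f(F_Q)<h/8$ or $\hat\alpha(Q)>M\mu(Q)$. Let $\cT(R)$ consist of the cubes of $\cD(R)$ that are contained in no stopped cube. Then $R\in\cT(R)$, and
\begin{equation}\label{e:transversal}
f(F_Q)\geq h/8,\quad\hat\alpha(Q)\leq M\mu(Q),\quad|F_Q|\leq8M\qquad\text{for }Q\in\cT(R).
\end{equation}

The stopped cubes with $\hat\alpha(Q)>M\mu(Q)$ have mass at most $C_2\mu(R)/M$. Let $\cA$ consist of $\cT(R)$, these cubes, and their descendants in $\cD(R)$. The cubes outside $\cA$ contribute at most $\frac h8\mu(R)$ to the sum in \eqref{e:flux}. So \eqref{e:capacity} and \eqref{e:w} give
\[
\frac h2\mu(R)\leq\frac h8\mu(R)+8\sum_{Q\in\cA}\alpha(Q)\leq\frac h4\mu(R)+8C_1\sum_{Q\in\cT(R)}w(Q)+\frac CM\mu(R).
\]
Fix $M\sim1$ so large that $C/M\leq h/8$. Then
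\begin{equation}\label{e:pay}
\mu(R)\lec\sum_{Q\in\cT(R)}w(Q).
\end{equation}

We run this construction starting from $R_0$, and restart it, with a new flow, at every stopped cube. We do so only at cubes of generation at most $J-m_0$, and we call the cubes where it starts {\it roots}. The families $\cT(R)$ are disjoint, so \eqref{e:pay} and \eqref{e:w} give
\begin{equation}\label{e:roots}
\sum_{R\text{ a root}}\mu(R)\lec\mu(R_0).
\end{equation}
Put $\theta=h/(64M)$. By \eqref{e:transversal}, $\dist(F_Q/|F_Q|,V)\geq\theta$ for all $Q\in\cT(R)$.

\subsection{Freezing the direction}

Let $\tau\in(0,1)$, $K\geq1$ and $m\geq1$ be parameters, to be chosen in terms of $\eta$. For a root $R$, define $\cS_R\subseteq\cT(R)$ in layers. The first layer is $\{R\}$. For each $S$ in a layer, the next layer contains the maximal cubes $Q\in\cT(R)$ below $S$ with $|F_Q-F_S|>\tau$. We claim that
\begin{equation}\label{e:freeze}
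\|\cS_R\|\lec_\tau\mu(R).
\end{equation}

Consider the disjoint union $\Omega=R\sqcup\cD(R)$. Give it the measure $\hat\mu$ that equals $\mu$ on $R$ and has an atom of mass $\alpha(P)$ at each $P\in\cD(R)$. Then $\hat\mu(\Omega)\lec\mu(R)$. Let $G:\Omega\to Y\times\R$ equal $(0,1)$ on $R$ and $(T(P)/\alpha(P),0)$ at each atom $P$. This function is bounded. For $Q\in\cT(R)$, its mean over the set $\hat Q=Q\sqcup\cD(Q)$ is
\[
G_Q=(c_QF_Q,c_Q),\qquad c_Q=\frac{\mu(Q)}{\mu(Q)+\hat\alpha(Q)}\geq\frac1{1+M}.
\]
Therefore $|F_Q-F_S|\lec|G_Q-G_S|$ for $Q,S\in\cT(R)$.

Let $G_k$ be the conditional expectation of $G$ with respect to the sets $\hat S$, where $S$ runs over the first $k$ layers. If $Q$ is in layer $k+1$, then $|G_{k+1}-G_k|\gec\tau$ on $\hat Q$. Applying \eqref{e:pisier} to each component of $G$ gives $\tau^{q_Y}\sum_{Q\in\cS_R\setminus\{R\}}\hat\mu(\hat Q)\lec\hat\mu(\Omega)$. This proves \eqref{e:freeze}.

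Next, for $Q\in\cT(R)$ let
\[
\err(Q)=\ell(Q)\sum_{a\in N\cap KB_Q}|\sigma(a)|+\ell(Q)\sum_{e}\frac{|\omega(e)|}{\ell(P)} .
\]
The last sum is over the edges $e=(P,a,b)$ with $\ell(P)>\rho^m\ell(Q)$ and with $a$ or $b$ in $KB_Q$. A point lies in $\lec_K1$ balls $KB_Q$ of each generation. Summing geometric series, we get
\begin{equation}\label{e:err}
\sum_{Q\in\cT(R)}\err(Q)\lec_{K,m}\ell(R)\sum_a|\sigma(a)|+\hat\alpha(R)\lec\mu(R).
\end{equation}

Let $\cS'$ consist of all the families $\cS_R$ and all cubes of $\cD(R_0)$ of generation greater than $J-m_0$. This is a stopping family. Each nonempty $\Tree(S)$ of $\cS'$ has $S\in\cS_R$ for some root $R$, lies in $\cT(R)$, and satisfies
\begin{equation}\label{e:frozen}
|F_P-F_S|\leq\tau\quad\text{for all }P\in\Tree(S).
\end{equation}
Let $\cS$ be obtained from $\cS'$ by adding the cubes that are not $(K,m)$-deep for $\cS'$ and the cubes with $\err(Q)>\tau\mu(Q)$. By \eqref{e:roots}, \eqref{e:freeze}, \eqref{e:err} and Lemma \ref{l:deep}, we have $\|\cS\|\lec_{K,m,\tau}\mu(R_0)$.

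\subsection{Invariance}

Let $Q\in\cD(R_0)\setminus\cS$ have generation $j$ and lie in the tree $\Tree(S)\subseteq\cT(R)$ of $\cS'$. Put $v=F_S/|F_S|$ and $\ell=\ell(Q)$. To finish the proof, we show that $\R v$ is $\eta$-invariant at $Q$ if $K=3/\eta+1$, $m$ is large and $\tau$ is small.

Let $x\in X\cap\eta^{-1}B_Q$ and $|t|\leq\ell/\eta$, and define
\[
\varphi(y)=\int_0^t\psi\Big(\frac{y-x-t'v}{\eta\ell}\Big)\,dt' .
\]
Then $\varphi$ is supported in $(K-1)B_Q$, $|\varphi|\leq\ell/\eta$, $|\varphi'|\lec_\eta1$, and
\begin{equation}\label{e:derivative}
\varphi'(y)v=\psi\Big(\frac{y-x}{\eta\ell}\Big)-\psi\Big(\frac{y-x-tv}{\eta\ell}\Big).
\end{equation}
Also $|\varphi'(y)-\varphi'(y')|\leq\ve_m$ whenever $|y-y'|\leq5\rho^m\ell$. Here $\ve_m$ depends only on $m,\eta,\psi$, and tends to $0$ as $m\to\infty$.

Apply \eqref{e:div} to $g=\varphi|_N$. The right side is at most $\err(Q)/\eta$ in absolute value. The edges at cubes of generation less than $j+m$ contribute at most $2\err(Q)/\eta$ to the left side.

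Let $\cP$ be the set of cubes in $\cD_{j+m}$ that meet $KB_Q$. Since $Q$ is deep, $\cP\subseteq\Tree(S)$. Also $\|\cP\|\lec_\eta\mu(Q)$. Any remaining edge with $d\varphi(e)\neq0$ is at a cube contained in some $P\in\cP$. Every edge at a cube contained in $P$ has both endpoints in $5B_P$, and so satisfies $|d\varphi(e)-\varphi'(\zeta_P)\vec e\,|\leq8\ve_m$. Since $\hat\alpha(P)\leq M\mu(P)$, we conclude that
\[
\Big|\sum_{P\in\cP}\mu(P)\,\varphi'(\zeta_P)F_P\Big|\lec_\eta(\tau+\ve_m)\mu(Q).
\]
Replace $F_P$ by $F_S$, using \eqref{e:frozen}, and then replace the sum by an integral. The errors are of the same size. Since $|F_S|\geq h/8$, we obtain
\[
\Big|\int\varphi'(y)v\,d\mu(y)\Big|\lec_\eta(\tau+\ve_m)\mu(Q),
\]
with a constant independent of $m$ and $\tau$.

The first term on the right of \eqref{e:derivative} has integral $\gec_\eta\mu(Q)$. So if $m$ is large and $\tau$ is small, the second term has positive integral too. This means that $\dist(x+tv,X)\leq\eta\ell$, and Lemma \ref{l:direction} is proved. \qed

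\section{Proof of the Single Sheet Lemma}

Let $K=3d+5$, choose $m$ with $24\rho^m\leq\ve$, and let $\eta=\rho^m/(3d+1)$. By Lemma \ref{l:deep}, it suffices to show, for each $S$, that the $(K,m)$-deep cubes of $\Tree(S)$ for which \eqref{e:flat} fails have mass $\lec_\ve\mu(S)$.

Write $V=V_S$, and let $\pi:Y\to V$ be a linear projection of norm at most $d$. Normalize Lebesgue measure on $V$ so that the unit ball has measure $1$. For $z\in V$ let
\[
A_z=\{\zeta_P: P\text{ is a leaf of }S\text{ and }|\pi\zeta_P-z|\leq(d+1)\ell(P)\}.
\]
The leaves partition $S$, so
\begin{equation}\label{e:fibers}
\int_V\#A_z\,dz\lec\mu(S).
\end{equation}

\noindent{\bf Claim.} Let $Q\in\Tree(S)\cap\cD_j$ be deep, let $x\in X\cap3B_Q$, and let $z\in V$ with $|z-\pi\zeta_Q|\leq\ell_j$. Then $A_z$ has a point within $6\ell_{j+m}$ of $x^*:=x+z-\pi x$.

\medskip
We have $|z-\pi x|\leq(3d+1)\ell_j$. Invariance at $Q$ therefore gives $x_m\in X$ with $|x_m-x^*|\leq\eta\ell_j$. Since $\pi x^*=z$, we get $|\pi x_m-z|\leq\ell_{j+m}$.

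Suppose that $i\geq m$ and that $x_i\in X$ satisfies $|\pi x_i-z|\leq\ell_{j+i}$. Let $Q_i\in\cD_{j+i}$ contain $x_i$. If $Q_i\notin\Tree(S)$, we stop. Otherwise, invariance at $Q_i$ gives $x_{i+1}\in X$ within $\eta\ell_{j+i}$ of $x_i+z-\pi x_i$. Then
\[
|\pi x_{i+1}-z|\leq\ell_{j+i+1}\quad\text{and}\quad|x_{i+1}-x_i|\leq2\ell_{j+i}.
\]
All the points $x_i$ lie within $5\ell_{j+m}$ of $x^*$. Hence they lie in $KB_Q$, and so in $S$, because $Q$ is deep.

The process stops at some $i\leq J-j$, and then $Q_i$ is contained in a leaf $P$. Thus
\[
|\pi\zeta_P-z|\leq d\ell(P)+\ell_{j+i}\leq(d+1)\ell(P),
\]
so $\zeta_P\in A_z$. Since $Q$ is deep, $\ell(P)<\ell_{j+m}$. This proves the Claim.

Now suppose that $Q$ is deep and that \eqref{e:flat} fails at a point $y$. Apply the Claim to $x=y$ and to $x=\zeta_Q$. Since $y^*-\zeta_Q^*\in y-\zeta_Q+V$, we have $|y^*-\zeta_Q^*|>\ve\ell(Q)$. So for all $z$ in a set of measure $\ell(Q)^d$, the ball $KB_Q$ contains two points of $A_z$ at distance at least $\ve\ell(Q)/2$. By Lemma \ref{l:count}, for each $z$ this happens for $\lec_\ve\#A_z$ cubes. Integrating in $z$ and using \eqref{e:fibers}, we find that the sum of $\ell(Q)^d$ over all such cubes is $\lec_\ve\mu(S)$. \qed

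\section{Proof of the converse}

We now prove Lemma \ref{l:converse}. By H\"older's inequality it suffices to take $p=1$. We may ignore constant factors, since they can be absorbed in $\nu$. Call a family of cubes {\it Carleson} if, for every cube $Q$, its members contained in $Q$ have mass $\lec\mu(Q)$.

Fix $x_0\in X$ and let $\cC_0=\{Q:\ell(Q)>1+\dist(x_0,Q)\}$. This family has boundedly many cubes in each generation, so it is Carleson. We divide the other cubes into regions $\cT(R)$, starting from the maximal ones.

Given a starting cube $R$, choose a compact set $E_R\subseteq R$ with $\mu(E_R)\geq c\mu(R)$, where $c\gec1$, and an $L$-bi-Lipschitz map $f:E_R\to\R^d$. Stop at the maximal cubes $Q\subseteq R$ with $\mu(Q\cap E_R)<\frac c2\mu(Q)$, and use them as new starting cubes. Let $\cT(R)$ consist of the cubes in $R$ that are contained in no stopped cube. The stopped cubes miss a subset of $R$ of measure at least $\frac c2\mu(R)$. Hence the starting cubes form a Carleson family.

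Fix $R$. For $P\in\cT(R)$ choose $x_P\in P\cap E_R$, and put $z_P=f(x_P)$. As in \cite[Section 8]{DS91}, define the $1$-Lipschitz function
\[
\Delta(z)=\inf_{P\in\cT(R)}\big(|z-z_P|+\ell(P)\big),\qquad z\in\R^d .
\]
Its zero set $Z$ is contained in $f(E_R)$. Tile $\R^d\setminus Z$ by Whitney cubes $W$, so that $\Delta\sim\diam W$ on $2W$. Take a partition of unity $\phi_W$ subordinate to the cubes $2W$, with $|\nabla\phi_W|\lec1/\diam W$.

For each $W$, choose a cube that nearly attains the infimum at the center of $W$, and pass to a suitable ancestor. This gives $P_W\in\cT(R)$ with
\[
\dist(z_{P_W},W)\lec\diam W,\qquad\ell(P_W)\sim\min\{\diam W,\ell(R)\}.
\]
Let $\cW$ be the set of $W$ that meet $B(z_R,4L\ell(R))$. For these, $\ell(P_W)\sim\diam W$. If $Q\in\cT(R)$, the cubes $W\in\cW$ with $P_W\subseteq Q$ are disjoint and lie in $B(z_Q,C\ell(Q))$. Thus $\cC_R=\{P_W:W\in\cW\}$ has mass $\lec\mu(Q)$ below any $Q\in\cT(R)$, and $W\mapsto P_W$ is boundedly many to one on $\cW$. It follows that $\cC=\cC_0\cup\bigcup_R\cC_R$ is Carleson. For a large constant $\lambda$, define the Carleson measure
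\[
\nu=\mu\otimes\delta_0+\sum_{P\in\cC}\mu(P)\,\delta_{(\zeta_P,\lambda\ell(P))},
\]
where $\delta_0$ and $\delta_{(\zeta_P,\lambda\ell(P))}$ are point masses.

Let $B$ be a ball and let $u$ be Lipschitz. Take a cube $Q$ containing the center of $B$, with $\ell(Q)$ comparable to a sufficiently small multiple of $r_B$. If $Q\in\cC_0$, then $\osc(u,Q)\leq\lambda\ell(Q)Du(\zeta_Q,\lambda\ell(Q))$, and \eqref{e:partial} follows. So let $Q\in\cT(R)$.

Define $\tilde u=u\circ f^{-1}$ on $Z$, and $\tilde u=\sum_Wu(x_{P_W})\phi_W$ off $Z$. This function is continuous, is Lipschitz on $Z$, and has bounded gradient off $Z$. So it is Lipschitz on $\R^d$. At almost every point of $Z$ we have $|\nabla\tilde u|\leq L(\lip u)\circ f^{-1}$. For $W\in\cW$ put $o_W=\osc(u,\lambda B_{P_W})$. If $\lambda$ is large enough, then
\[
|\nabla\tilde u|\lec o_W/\ell(P_W)\ \text{ on }W,\qquad|u\circ f^{-1}-\tilde u|\leq o_W\ \text{ on }W\cap f(E_R).
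\]

The ball $U=B(z_Q,2L\ell(Q))$ contains $f(Q\cap E_R)$. Each $W$ that meets $U$ belongs to $\cW$ and has $\ell(P_W)\lec\ell(Q)$ and $P_W\subseteq CB_Q$. Also $f$ carries $\mu|_{E_R}$ to a measure comparable to Lebesgue measure on $f(E_R)$. The Euclidean Poincar\'e inequality on $U$ now gives
\begin{align*}
\int_{Q\cap E_R}|u-\tilde u_U|\,d\mu&\lec\ell(Q)\Big(\int_{CB_Q}\lip u\,d\mu+\sum_{W\cap U\neq\emptyset}\frac{o_W}{\ell(P_W)}\mu(P_W)\Big)\\
&\lec r_B\int_{\hat B}Du\,d\nu .
\end{align*}
Since $\mu(Q\cap E_R)\gec\mu(B)$, Chebyshev's inequality yields \eqref{e:partial}. \qed

\section{Sobolev inequalities}

\begin{proof}[Proof of Corollary \ref{c:sobolev}]
We verify \eqref{e:partial} with $\nu$ a multiple of $\mu\otimes\delta_0$. Under \eqref{e:PI}, apply that inequality on $\lambda^{-1}B$ with $g=\lip u$, and use Chebyshev's inequality.

Now assume \eqref{e:sobolev}. Let $B'=\frac12B$ and $t>r_B(\fint_B(\lip u)^p\,d\mu)^{1/p}$. For $j\in\Z$ put $u_j=(1-|u/t-j|)_+$. Then $\sum_ju_j=1$ and $\max_ju_j\geq1/2$. Also $\lip u_j\leq t^{-1}\lip u$, and at each point $\lip u_j$ vanishes for all but three values of $j$. Therefore
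\[
\sum_j\fint_B\big((r_{B'}\lip u_j)^p+u_j^p\big)\,d\mu\leq4 .
\]
Let $\kappa_j=\mu(B'\cap\{u_j>0\})/\mu(B')$. By H\"older's inequality and \eqref{e:sobolev},
\[
2^{-p}\leq\sum_j\fint_{B'}u_j^p\,d\mu\leq\sum_j\kappa_j^{1-p/q}\Big(\fint_{B'}u_j^q\,d\mu\Big)^{p/q}\leq4C^p\max_j\kappa_j^{1-p/q}.
\]
So $\kappa_j\gec1$ for some $j$. The oscillation of $u$ on $\{u_j>0\}$ is at most $2t$. Hence $\osc_\kappa(u,B)\leq2t$ for some $\kappa\gec1$, as required.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:measure}]
Let $X$ be the support of $\mu$ and let $q=sp/(s-p)$. Lower regularity follows from a standard iteration. For $x\in X$ and $r>0$, put $a_j=r^{-s}\mu(B(x,(1+2^{-j})r/2))$. Testing with cutoff functions gives $a_{j+1}\leq(C2^j)^qa_j^{q/p}$. If $a_0$ were below a constant depending only on $C,p,s$, then $a_j$ would tend to $0$. This is impossible because $\mu(B(x,r/2))>0$. So $X$ is Ahlfors $s$-regular.

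Next let $u$ be a compactly supported Lipschitz function on $X$. Take a smooth partition of unity $\phi_i$ subordinate to balls $B_i$ of radius $t$ with bounded overlap, such that $|\nabla\phi_i|\lec1/t$. By extension and mollification, choose smooth $u_i$ with $|\nabla u_i|\leq\Lip(u|_{X\cap B_i})$ and with $|u_i-u|\leq t^2$ on $X\cap B_i$. Take $u_i=0$ if $u$ vanishes on $X\cap B_i$. For $x\in X$,
\[
\Big|\nabla\sum_i\phi_iu_i\Big|(x)\leq\Lip(u|_{X\cap B(x,2t)})+Ct .
\]
Letting $t\to0$ gives $\|u\|_{L^q(\mu)}\leq C\|\lip u\|_{L^p(\mu)}$. Applying this to the product of a Lipschitz function and a cutoff gives \eqref{e:sobolev}. Now use Corollary \ref{c:sobolev}.
\end{proof}

\section{Sharpness}\label{s:sharp}

\subsection{Proof of Theorem \ref{t:sharp}}

The construction is inspired by Laakso's spaces \cite{Laa00} and by the embedding of diamond graphs in \cite{JS09}. Put $\gamma=1-2/p$. In this subsection implied constants depend only on $p$.

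Fix $N\geq1$. By James's theorem \cite{Jam72} (see also \cite{Pis16}), a space that is not superreflexive contains vectors $x_1,\dots,x_{2^{N+1}}$ of norm at most $1$ such that $|\sum_{i\in I}a_i|\leq4|\sum_ia_ix_i|$ for all scalars $a_i$ and all intervals $I$ of indices. Identify binary words $\sigma$ of length at most $N+1$ with dyadic intervals of indices. Let $v_\sigma$ be the average of the $x_i$ over $\sigma$. For words of length at most $N$, define $w_\sigma$ by
\[
v_{\sigma0}=v_\sigma+w_\sigma,\qquad v_{\sigma1}=v_\sigma-w_\sigma .
\]
For words of a common length we have
\begin{equation}\label{e:james}
\tfrac14\max|a_\sigma|\leq\Big|\sum a_\sigma v_\sigma\Big|\leq\sum|a_\sigma| .
\end{equation}

\noindent{\bf Step 1: cells.} We build sets $Z_0,\dots,Z_N$, where $Z_k$ is a finite union of {\it $k$-cells}. A $k$-cell of type $\sigma$, where $\sigma$ has length $k$, is a parallelogram $a+r_k([0,1]v_\sigma+[0,1]w_\sigma)$. Its {\it base} is $a+r_k[0,1]v_\sigma$. The measure $\mu_k$ spreads mass $r_k^2$ uniformly on each $k$-cell. We start with one $0$-cell, with $a=0$ and $r_0=1$.

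Given $Z_k$, choose an even integer $n=n_k$, large in terms of $Z_k$, and put $r_{k+1}=r_k/n$. Divide each $k$-cell into $n^2$ equal parallelograms. Call $a+r_{k+1}(iv_\sigma+jw_\sigma)$ a {\it grid point} if $i+j$ is even. Each small parallelogram has exactly one diagonal joining grid points, and this diagonal is a translate of $r_{k+1}[0,1]v_{\sigma0}$ or of $r_{k+1}[0,1]v_{\sigma1}$. The $n^2$ cells with these bases are the {\it children} of the cell, and $Z_{k+1}$ is the union of all children.

The descendants of a $k$-cell in any later generation have total mass $r_k^2$, and their union is within Hausdorff distance $\lec r_{k+1}$ of the cell. We take $n$ so large that any $k$-cells that all come within $Cr_{k+1}$ of one point have a common point. Here $C$ is a large absolute constant.

We claim that two distinct $k$-cells that meet are of one of two kinds. Either they have the same type and differ by the translation $\pm r_kv_\sigma$, in which case we call them {\it adjacent}, or they have different types and meet only in a common corner. Moreover, no point lies in more than four $k$-cells.

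We argue by induction. Call the union of the children of one cell, or of two adjacent cells, a {\it block}. By \eqref{e:james}, the vectors $v_{\sigma0},v_{\sigma1},w_{\sigma0},w_{\sigma1}$ are uniformly independent. In these coordinates a block is a diagonal square grid in a rectangle, with a square erected on each edge. The two families of squares point in two new directions. So the claim holds within a block.

If two $k$-cells of different types share a corner $z$, then \eqref{e:james} gives
\begin{equation}\label{e:corner}
|x-z|+|y-z|\lec|x-y|
\end{equation}
for $x$ in the first cell or its children and $y$ in the second cell or its children. So their children meet only at $z$. Exactly one child of each contains $z$, and $z$ is a corner of that child. Finally, consider the children through a given point. Either they lie in one block, or the point is a corner of all their parents and each parent contributes one child. In both cases there are at most four. This proves the claim.

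It follows that boundedly many $k$-cells come within distance $\lec r_k$ of any point. Indeed, their parents have a common point, and each parent has boundedly many children nearby. For $r_{k+1}\leq r\leq r_k$, the number of $(k+1)$-cells within distance $\sim r$ of a point of $Z_N$ is therefore $\sim(r/r_{k+1})^2$. So $(Z_N,\mu_N)$ is Ahlfors $2$-regular with an absolute constant.

\medskip\noindent{\bf Step 2: a Morrey inequality.} For $u$ continuous on $Z_k$ and in $W^{1,p}$ on each cell, put
\[
\cE_k(u)=\sum_{\text{cells}}\int\tfrac12\big(|\partial_{v_{\sigma0}}u|^p+|\partial_{v_{\sigma1}}u|^p\big)\,d\mu_k ,
\]
where $\sigma$ is the type of the cell. Let $M_k$ be the least constant such that
\begin{equation}\label{e:morrey}
|u(x)-u(y)|\leq M_k|x-y|^\gamma\cE_k(u)^{1/p}
\end{equation}
for all such $u$ and all $x,y\in Z_k$. We show that the $n_k$ can be chosen so that $M_N\lec1$.

First, the inequality at level $k+1$ holds with a constant $\lec1$ for $x,y$ in one block. Indeed, Morrey's inequality on each child controls the difference of $u$ across its base. Interpolating the values at the grid points, we get a function on the rectangle with $p$-energy $\lec\cE_{k+1}(u)$. Morrey's inequality on the rectangle then handles pairs of grid points. If $x$ and $y$ lie in children that meet, we pass through a common point $z$ satisfying \eqref{e:corner}. Otherwise $|x-y|\gec r_{k+1}$, and we pass through nearby grid points.

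Let $t_k>0$ be less than a third of the distance between any two disjoint $k$-cells, and take $n$ so large that $r_{k+1}<t_k$. By the block estimate and \eqref{e:corner}, the inequality at level $k+1$ holds with a constant $M_*\lec1$ whenever $|x-y|\leq t_k$.

We claim that $M_{k+1}\leq M':=\max\{M_k,M_*\}+2^{-k}$ for all large $n$. If not, then along a sequence $n\to\infty$ there are functions $u_n$, with $u_n(0)=0$ and $\cE_{k+1}(u_n)\leq1$, and points $x_n,y_n$ with
\[
|u_n(x_n)-u_n(y_n)|>M'|x_n-y_n|^\gamma .
\]
Necessarily $|x_n-y_n|>t_k$. Since $Z_k$ is connected and has finitely many cells, the $u_n$ are uniformly $\gamma$-H\"older. Extend them to the span of the $x_i$ with the same H\"older constant, and pass to a locally uniform limit $u$.

Fix a $k$-cell $\Pi$ of type $\sigma$ and $i\in\{0,1\}$. Let $\Pi_i$ be the union of its children of type $\sigma i$. This is a union of strips parallel to $v_{\sigma i}$ that run across $\Pi$, and $\mu_{k+1}|_{\Pi_i}$ converges weakly to $\frac12\mu_k|_\Pi$. Let $\varphi$ be a smooth function supported in the interior of $\Pi$, extended to be constant along $w_{\sigma0}$ and $w_{\sigma1}$. Integrating by parts along the strips gives
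\[
\int_{\Pi_i}u_n\,\partial_{v_{\sigma i}}\varphi\,d\mu_{k+1}=-\int_{\Pi_i}\varphi\,\partial_{v_{\sigma i}}u_n\,d\mu_{k+1}.
\]
Passing to the limit and using duality, we find that $u\in W^{1,p}(\Pi)$ and
\[
\frac12\int_\Pi|\partial_{v_{\sigma i}}u|^p\,d\mu_k\leq\liminf_n\int_{\Pi_i}|\partial_{v_{\sigma i}}u_n|^p\,d\mu_{k+1}.
\]
Now $v_{\sigma i}$ is the average of $v_{\sigma i0}$ and $v_{\sigma i1}$. Summing and using convexity, we get $\cE_k(u)\leq1$. Then \eqref{e:morrey} fails at the limits of $x_n$ and $y_n$, a contradiction. This proves the claim, and $M_N\lec1$ follows because $M_0\lec1$.

\medskip\noindent{\bf Step 3: many balls are not flat.} Let $1\leq k\leq N$. There are $\gec r_k^{-2}$ grid points $z$ that lie in the middle third, in both coordinates, of a $(k-1)$-cell. Let $c>0$ be a small absolute constant. If $n_{k-1}$ is large, then $Z_k\cap B(z,cr_k)$ lies in two strips of different types, which meet only at $z$ and satisfy \eqref{e:corner}. Take $n_k$ large as well, so that $Z_N$ is much closer than $cr_k$ to $Z_k$.

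Let $cr_k/4\leq r\leq cr_k/2$ and $x\in Z_N\cap B(z,r/100)$. The annulus $\{y\in Z_N:r/4\leq|y-x|\leq3r/4\}$ splits into two parts at distance $\gec r$. Each part has a point whose distance from $x$ is within $r/10$ of $r/2$. Annuli in a normed plane are connected. So $Z_N\cap B(x,r)$ is at Gromov--Hausdorff distance $\gec r$ from the ball of radius $r$ in any normed plane. Summing over $z$ and $k$, we see that these pairs $(x,r)$ form a set of measure $\gec N$ for $d\mu_N\,dr/r$.

\medskip\noindent{\bf Step 4: assembly.} Write $Z^N$ for the set $Z_N$, $Y_N$ for the span of the $x_i$, and $e_N$ for the vector $v_\emptyset$ in the $N$-th construction. Both $0$ and $e_N$ are corners of cells in every generation. Closed subspaces of $Y$ of finite codimension are not superreflexive. So by Mazur's argument for basic sequences, we can arrange that
\[
|y|\leq2|y+y'|\quad\text{for }y\in Y_1+\dots+Y_N\text{ and }y'\in\textstyle\sum_{M>N}Y_M .
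\]
Let $b_N=\sum_{M<N}2^{-M}e_M$ and $X_N=b_N+2^{-N}Z^N$. Let $X$ be the closure of $\bigcup_NX_N$, and let $\mu$ be the sum of the rescaled measures.

If $x\in X_N$ and $y\in X_M$ with $M>N$, then $|x-b_{N+1}|+|y-b_{N+1}|\lec|x-y|$. If $M\geq N+2$, then also $2^{-N}\lec|x-y|$. Hence $X$ is compact and Ahlfors $2$-regular. Chaining \eqref{e:morrey} through the points $b_N$ gives
\begin{equation}\label{e:global}
|u(x)-u(y)|\lec|x-y|^\gamma\|g\|_{L^p(\mu)}
\end{equation}
for Lipschitz $u$ with upper gradient $g$, since $g$ dominates the directional derivatives almost everywhere.

Let $x,y\in B\cap X$ with $t=u(y)-u(x)>0$. Apply \eqref{e:global} to $\chi\min\{t,(u-u(x))_+\}$, where $\chi$ is a cutoff that equals $1$ on $B$, is supported in $\lambda B$, and has $\Lip(\chi)\lec1/(\lambda r_B)$. We get
\[
t\lec r_B^\gamma\|g\|_{L^p(\lambda B)}+t\lambda^{-\gamma}.
\]
For large $\lambda$ the last term is absorbed, and \eqref{e:PI} follows.

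The balls in Step 3 are far from $0$ and $e_N$, relative to their radii, when the $n_k$ are large. So their copies in $X_N$ meet no other piece. By \cite[Theorem A]{BHS23}, if an Ahlfors $2$-regular metric space is UR, then for each $\ve>0$ the following holds. The restriction of $d\mu\,dr/r$ to the pairs $(x,r)$ for which $B(x,r)$ is at Gromov--Hausdorff distance more than $\ve r$ from the $r$-ball of every normed plane is a Carleson measure. By Step 3, $X$ is not UR. \qed

\subsection{The exponent must be finite}

Divide $[0,1]^3$ into $11^3$ equal cubes. Keep the $116$ cubes that meet an edge of $[0,1]^3$, and five more, each sharing a face with one of those. Iterating gives an Ahlfors $2$-regular self-similar set $K$. Let $\Gamma_k\subseteq K$ be the union of the edges of the cubes of generation $k$. These graphs increase with $k$. They are uniformly quasiconvex, because cubes of one generation that touch share a vertex, and the edges of the children of a cube form a connected graph. Let
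\[
X=(K\times\{0\})\cup\bigcup_k\Gamma_k\times[0,11^{-2k}]\subseteq\R^4 .
\]
In a ball of radius $r\sim11^{-j}$, the rectangles with $k\leq j$ lie in $\Gamma_j\times\R$. Those of generation $k>j$ have area $\lec11^{-k}r^2$. So $X$ is upper $2$-regular. Lower regularity at a point of height $t$ comes from $K$ if $r\geq2t$, and from a rectangle otherwise.

The rectangles are dense in $X$. Any two points on them are joined within the rectangles by a path of length comparable to their distance: move in the appropriate $\Gamma_k$ at the lower of the two heights, and then vertically. On a rectangle, the gradient of a Lipschitz function is bounded almost everywhere by any upper gradient. Hence $\osc(u,B)\lec r_B\|g\|_{L^\infty(\lambda B)}$, which gives \eqref{e:PI} with $p=\infty$.

On the other hand, every ball centered on $K\times\{0\}$ contains the edges of a cube of comparable size. So $X$ has no tangent plane on a set of positive measure. Being Ahlfors regular, it is therefore not even rectifiable.

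\subsection{Doubling is not enough}

For $k\geq1$ let $r_k=2^{-k^2}$, and let $\phi_k(t)$ be the distance from $t$ to the odd multiples of $r_k$. Define $F:\R\times\{\pm1\}^{\mathbb N}\to\R\oplus\ell^2$ by
\[
F(t,\epsilon)=\big(t,(2^{-k}\epsilon_k\phi_k(t))_{k\geq1}\big).
\]
Let $\mu$ be the image of the product of Lebesgue measure and the coin-tossing measure.

Fix $B=B(F(t,\epsilon),r)$, and let $I=\{k:r_k>r/8\}$. The set
\[
P=\{(t',\epsilon'):|t'-t|\leq r/8,\ \epsilon'_k=\epsilon_k\text{ for }k\in I\}
\]
is mapped into $B$. Conversely, $F(t',\epsilon')\in B$ forces $|t'-t|\leq r$, and it forces $\epsilon'_k=\epsilon_k$ unless $\phi_k(t)\leq2^kr$. If $k<j<i$ are three such exceptional indices in $I$, then
\[
r_j\leq\phi_k(t)+\phi_j(t)\leq2^{j+1}r<2^{j+4}r_i\leq2^{3-j}r_j ,
\]
so $j<3$. There are thus at most three exceptions, and $\mu(B)\sim r2^{-\#I}$. Hence $\mu$ is doubling, its support has Hausdorff dimension $1$, and it vanishes on every set of finite length. In particular it is not rectifiable.

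Let $u$ be Lipschitz and put $U=u\circ F$, so that $|\partial_tU|\leq2(\lip u)\circ F$ almost everywhere. For $k\notin I$, let $\mathbb E_k$ denote averaging over the $k$-th sign. The function $U-\mathbb E_kU$ vanishes at the zeros of $\phi_k$, so
\[
\|U-\mathbb E_kU\|_{L^1(P)}\lec r_k\|\partial_tU\|_{L^1(P)}.
\]
Sum over $k\notin I$, and apply the one-dimensional Poincar\'e inequality to the average of $U$ over all these signs. This gives $\|U-U_P\|_{L^1(P)}\lec r\int_B\lip u\,d\mu$. By Chebyshev's inequality, \eqref{e:partial} holds with $p=1$ and $\nu$ a multiple of $\mu\otimes\delta_0$.

\end{document}
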